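\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\dist}{\mathrm{dist}}

\title{Broadcast Connectivity with Nearly Logarithmic\\ Communication per Vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study graph connectivity in the broadcast congested clique, where each of $n$ vertices knows its neighbors and broadcasts $b$ bits per round. For $b=1$, the best known algorithm takes $O(\log^2 n/\log\log n)$ rounds, while the known lower bounds are $\Omega(\log n)$ and do not cover randomized algorithms for the decision problem. We determine the randomized complexity up to a factor of $(\log\log n)^2$. We compute a spanning forest with high probability in $O(\log n\,(\log\log n)^2)$ rounds, and we prove that deciding connectivity with high probability takes $\Omega(\log n)$ rounds. For $b=\log n$ the same algorithm takes $O(\log^{2/3}n)$ rounds, so the $O(\log n/\log\log n)$ bound of Jurdzi\'nski and Nowicki is not optimal for randomized algorithms. The algorithm builds on an idea of Ganguly and Woodruff from frequency moment estimation: use sketches too short to succeed on every item, and prove that only a few items fail.
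\end{abstract}

\section{Introduction}\label{sec:intro}

The broadcast congested clique, $\mathrm{BCC}(b)$, is the multi-round version of distributed graph sketching. The input is an undirected graph $G$ on the vertex set $[n]=\{1,\dots,n\}$. Each vertex is a player who knows $n$, its own name, and the names of its neighbors. In each round, all vertices simultaneously broadcast $b$ bits, and every vertex sees every message. Local computation is free, and the cost is the number of rounds. In particular, the cost in $\mathrm{BCC}(1)$ is the number of bits that each vertex speaks.

The \emph{connectivity} problem is to decide whether $G$ is connected. In the \emph{spanning forest} problem, all vertices must learn the same spanning forest of $G$, and hence its connected components. An algorithm succeeds \emph{with high probability} if it fails on each input with probability at most $n^{-c}$, for a constant $c\ge1$ of our choice.

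Randomized one-round protocols are well understood. The sketch of Ahn, Guha and McGregor \cite{agm} uses $O(\log^3 n)$ bits per vertex, which is optimal for spanning forest \cite{ny} and for connectivity \cite{yu}. See \cite{hl,rt} for recent work on deterministic and tiny-error one-round protocols. If vertices may send different messages to different recipients, then $O(1)$ rounds with $O(\log n)$-bit messages suffice \cite{jnmst}.

Less is known about several rounds of short broadcasts. Bor\r{u}vka's algorithm takes $O(\log n)$ rounds for $b=\log n$. Montealegre and Todinca \cite{mt} use $O(r)$ rounds with $b=n^{1/r}\log n$. Jurdzi\'nski and Nowicki \cite{jn} reduced the number of rounds for $b=\log n$ to $O(\log n/\log\log n)$, which gives $O(\log^2n/\log\log n)$ for $b=1$. To our knowledge these have remained the best bounds, even with randomness. Pai and Pemmaraju \cite{pp} proved $\Omega(\log n)$ lower bounds in $\mathrm{BCC}(1)$ for deterministic connectivity and for randomized computation of connected components. Their randomized lower bound for the decision problem is in a weaker model, where vertices do not know the names of their neighbors. Thus it has been open whether the complexity in $\mathrm{BCC}(1)$ is close to $\log n$ or to $\log^2n$. Table~\ref{tab} lists the upper bounds.

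\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
Algorithm & Rounds for $b=1$ & Rounds for $b=\log n$\\
\hline
Bor\r{u}vka & $O(\log^2 n)$ & $O(\log n)$\\
\cite{jn} & $O(\log^2 n/\log\log n)$ & $O(\log n/\log\log n)$\\
\textbf{Theorem~\ref{thm:ub}} & $O(\log n\,(\log\log n)^2)$ & $O(\log^{2/3}n)$\\
\hline
\end{tabular}
\caption{Upper bounds for connectivity in $\mathrm{BCC}(b)$. The first two algorithms are deterministic and ours is randomized.}\label{tab}
\end{table}

\subsection{Our Contributions}

We show that the answer is close to $\log n$.

\begin{theorem}\label{thm:ub}
For $1\le b\le\log n$, a spanning forest can be computed with high probability in $\mathrm{BCC}(b)$ in
\[
O\left(\frac{\log n}{b^{1/3}}+\frac{\log n\,(\log\log n)^2}{b}\right)
\]
rounds. For $b\ge\log^{3/2}n$, $O(\sqrt{\log n})$ rounds suffice. Shared randomness is not needed.
\end{theorem}

\begin{theorem}\label{thm:lb}
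Deciding connectivity in $\mathrm{BCC}(b)$ with error probability at most $1/(20\ln n)$ requires $\Omega(\log n/b)$ rounds. With error probability at most $1/3$ it requires $\Omega(\log n/(b\log\log n))$ rounds. Both bounds hold with shared randomness.
\end{theorem}

Hence in $\mathrm{BCC}(1)$, the high-probability complexity of connectivity, of connected components and of spanning forest lies between $\Omega(\log n)$ and $O(\log n\,(\log\log n)^2)$. The upper bound also covers bipartiteness: two-color the forest, and let each vertex check its own edges.

We do not remove the remaining factor of $(\log\log n)^2$. For $b=\log n$ we improve the exponent of $\log n$ from $1$ to $2/3$, but prove no superconstant lower bound. We also do not improve the deterministic bounds.

\subsubsection{Overview of Upper Bound}

Naming an edge takes $\log n$ bits, so for $b=1$ a vertex can afford to name very few edges. It can, however, afford $\log n$ one-bit exchanges with its neighbors. We use these to reduce to a graph of small maximum degree, and then solve that graph with short sketches.

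\textbf{Reducing the Degree.}
We begin with the random-shift clustering of Miller, Peng and Xu \cite{mpx}, in the way it is used for spanners \cite{mpvx,en}. Afterwards each vertex touches few clusters, but a cluster may be touched by very many vertices. To correct this, each vertex announces one random pair of the clusters it touches. We show that afterwards, for \emph{every} set of clusters, few vertices touch two members that are not yet known to be connected. The clusters can therefore be peeled off in layers, as in \cite{be}, using two bits per layer. What remains unknown is a graph $H$ of maximum degree $D$, where $D=\mathrm{polylog}(n)$ for $b=1$ and $D=2^{O(\log^{1/3}n)}$ for $b=\log n$.

\textbf{The Shelves.}
We reveal $H$ in $O(\log D)$ stages, which we call shelves, doubling the sampling rate from one to the next. A shelf contains only the newly sampled edges that join different components of the previous sample. The sampling argument of Karger, Klein and Tarjan \cite{kkt} shows that any fixed node set is likely to span few such edges. Each node sends a sketch from which up to $k$ of its edges can be recovered. As in Becker et al.\ \cite{becker}, we repeatedly decode a node and subtract its edges from the other sketches. This gets stuck only on a subgraph of minimum degree greater than $k$.

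To make \emph{every} node decodable, our analysis would need $k$ of order $\sqrt{\log n}$. That would give about $\log^{3/2}n$ rounds for $b=1$, and $\log^{3/4}n$ rounds for $b=\log n$. Here we use the idea behind the shelf structure of Ganguly and Woodruff \cite{gw}. They keep a geometric sequence of sketches, most of which have too few repetitions for a union bound. They show instead that with $w$ repetitions, only $O(\log(1/\delta)/w)$ items fail, except with probability $\delta$.

We prove a local form of this statement. With $k=O(\log D)$, each connected piece of undecoded nodes has only $O(\log n/k)$ nodes, with high probability. Restricting the count to connected sets is the shattering technique \cite{beck,beps}, and it is the reason that we need $H$ to have bounded degree. In \cite{gw} the failed items are absorbed into the approximation error. We need an exact answer, so we repair each piece with $O(\log\log n)$ steps of Bor\r{u}vka's algorithm.

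\subsubsection{Overview of Lower Bound}

The hard inputs encode a permutation, and the graph is connected exactly when the permutation is a single cycle. As in \cite{pp}, we cross two edges to turn one cycle into two. When vertices know the names of their neighbors, a crossing changes the inputs of four vertices, and it may change the transcript. However, the permutations with a given transcript are the perfect matchings of some bipartite graph. We show that in any bipartite graph, all but relatively few perfect matchings admit many crossings within that graph. The proof uses the method of conditioning on random coordinates to reduce correlations \cite{rtan}.

\section{The Lower Bound}\label{sec:lb}

Throughout the paper $n$ is sufficiently large, $\log$ is to base $2$, and entropy is measured in nats.

Let $m=\lfloor n/2\rfloor$. For a permutation $\pi$ of $[m]$, the graph $G_\pi$ has vertices $x_1,\dots,x_m,y_1,\dots,y_m$ and edges $x_iy_i$ and $x_iy_{\pi(i)}$ for $i\in[m]$. If $n$ is odd, we attach the last vertex to $x_1$. The components of $G_\pi$ correspond to the cycles of $\pi$.

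For $\Gamma\subseteq[m]\times[m]$, write $\pi\subseteq\Gamma$ if $(i,\pi(i))\in\Gamma$ for all $i$. A pair $\{i,j\}$ of distinct indices is \emph{switchable} for such a $\pi$ if $(i,\pi(j))$ and $(j,\pi(i))$ are in $\Gamma$. Exchanging $\pi(i)$ and $\pi(j)$ then gives another permutation contained in $\Gamma$, for which $\{i,j\}$ is again switchable. Let $\sw(\pi)$ be the number of switchable pairs. The following lemma is proved in Appendix~\ref{app:lb}.

\begin{lemma}\label{lem:switch}
For every $\Gamma$, at most $m^{0.99m}$ permutations $\pi\subseteq\Gamma$ have $\sw(\pi)<m^{3/2}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Consider an algorithm with error at most $1/(20\ln n)$. Add a round in which the vertices announce their outputs, and let $t$ be the total number of rounds. Suppose that $nbt\le0.005\,m\log m$. Let $Y$ be the set of permutations with one cycle, and $N$ the set with exactly two. Then $|Y|=(m-1)!$ and $|N|=|Y|\sum_{i<m}1/i\le|Y|\ln n$. Fix the random bits so that the algorithm errs on at most $|Y|/10$ members of $Y\cup N$.

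Whether $x_i$ behaves according to a given transcript depends only on $\pi(i)$. For $y_j$ it depends only on $\pi^{-1}(j)$. So the permutations that produce a given transcript are exactly the $\pi\subseteq\Gamma$, for some $\Gamma$. Define $\sw(\pi)$ with respect to the set $\Gamma$ of the transcript of $\pi$. There are at most $2^{nbt}\le m^{0.005m}$ transcripts. By Lemma~\ref{lem:switch}, at most $m^{0.995m}=o(|Y|)$ permutations have $\sw(\pi)<m^{3/2}$. Thus at least $0.8|Y|$ members of $Y$ are accepted and have $\sw(\pi)\ge m^{3/2}$.

Let each of these send mass $1/\sw(\pi)$ to each permutation $\rho$ obtained from it by one switch. Such a $\rho$ lies in $N$ and has the same transcript, so it is wrongly accepted. A switch affects the switchability of at most $2m$ pairs, so $\sw(\rho)\le\sw(\pi)+2m\le2\sw(\pi)$. Hence $\rho$ receives at most $2/\sw(\rho)$ from each of at most $\sw(\rho)$ senders, and at most $2$ in total. It follows that at least $0.4|Y|$ members of $N$ are accepted, a contradiction. Therefore $t=\Omega(\log n/b)$. The added round does not affect this bound, since the algorithm needs at least one round: for $b$ of order $\log n$ or more, that is all the bound asserts.

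For error $1/3$, take the majority of $O(\log\log n)$ independent runs and apply the first bound.
\end{proof}

\section{Algorithm}\label{sec:algo}

We first assume shared randomness, and remove it in the proof of Theorem~\ref{thm:ub}. Something is \emph{public} if it is determined by the shared randomness and the messages so far. In a \emph{short round} each vertex broadcasts one bit. In a \emph{long round} it broadcasts $O(\log n)$ bits, which takes $O(\lceil\log n/b\rceil)$ rounds of $\mathrm{BCC}(b)$. Let $N[v]$ consist of $v$ and its neighbors in $G$.

\subsection{Computing a Spanning Forest}

\emph{Parameters.} Let $\lambda$ be an integer with $2\le\lambda\le n$, and set
\begin{gather*}
\mu=\lceil(c+3)\ln n\rceil,\qquad R=\lceil\mu/\ln\lambda\rceil,\qquad d=6\lambda^3\mu,\qquad\kappa=2d^2\mu,\\
q=\frac1{\lambda\kappa d},\qquad D=\frac\mu q,\qquad L=\lceil\log D\rceil .
\end{gather*}
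Note that $\log D=\Theta(\log\lambda+\log\log n)$. Let $k\ge64\ln D$ be an integer, and let $z=32\mu/k$.

\medskip\noindent
\emph{Step 1: Clusters.} Each vertex $u$ draws an independent shift $s_u\in\{0,1,2,\dots\}$ with $\Pr[s_u\ge j]=\lambda^{-j}$. We count it as a failure if some shift exceeds $R$. Define
\[
\tau(v)=\min_u\,\bigl(R-s_u+\dist(u,v)\bigr).
\]
In short rounds $j=0,\dots,R$, vertex $v$ sends $1$ the first time that either $j=R-s_v$ or a neighbor sent $1$ in round $j-1$. It does so in round $\tau(v)$. In one long round, each $v$ that has a neighbor $w$ with $\tau(w)=\tau(v)-1$ names one such neighbor as its parent. The parent edges form a public forest. The vertex sets of its trees are the \emph{clusters}.

Let $B$ be the bipartite graph whose nodes are the vertices of $G$ on one side and the clusters on the other. It has an edge $(v,X)$, of weight $|N[v]\cap X|$, whenever this weight is positive. We then say that $v$ \emph{touches} $X$. Since clusters are connected, two vertices are connected in $B$ if and only if they are connected in $G$. Vertex $v$ knows its edges in $B$ and their weights.

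\medskip\noindent
\emph{Step 2: Groups.} Each vertex $v$ that touches at least two clusters announces a uniformly random pair $X,X'$ of them. This makes the edges $(v,X)$ and $(v,X')$ public. The \emph{groups} are the classes of the equivalence relation on clusters generated by the announced pairs. For a set $W$ of clusters, a vertex is \emph{$W$-split} if it touches two members of $W$ that lie in different groups.

\medskip\noindent
\emph{Step 3: Peeling the clusters.} Let $W_0$ be the set of all clusters. For $j=0,\dots,R-1$, use two short rounds. In the first, each $W_j$-split vertex sends $1$ independently with probability $q$, and the other vertices send $0$. In the second, each vertex $w$ reports whether some vertex of $N[w]$ sent $1$. Let $W_{j+1}$ be the set of clusters in $W_j$ touched by a vertex that sent $1$. This set is public. We count it as a failure if $W_R\ne\emptyset$.

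Let $\ell(X)$ be the last $j$ with $X\in W_j$. Let $r(v)$ be the first $j$ for which $v$ is not $W_j$-split. In one long round, each $v$ announces $r(v)$ and one cluster of $W_{r(v)}$ that it touches, if there is one. Define $H$ to be the subgraph of $B$ with the same nodes and with the edges
\[
\{(v,X)\in B:\ \ell(X)<r(v)\}.
\]

\medskip\noindent
\emph{Sketching a set of edges.} Call $E\subseteq B$ \emph{publicly specified} if it is the intersection of $B$ with a public set of pairs $(v,X)$. The edge set of $H$ is one example. For such an $E$, vertex $v$ knows its own edges in $E$. A member $w$ of a cluster $X$ knows the set of $v\in N[w]$ with $(v,X)\in E$. The weighted adjacency vector of $X$ in $E$ is the sum, over $w\in X$, of the indicator vectors of these sets.

Number the nodes of $B$ by distinct integers in $[2n]$, and let $\F$ be a field of prime order between $e^\mu$ and $2e^\mu$. The \emph{sketch} of a vector $a\in\F^{2n}$ consists of
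\[
\sum_y a_y\,y^i\quad(0\le i<2k)\qquad\text{and}\qquad\sum_y a_y\,\varphi(y),
\]
where $\varphi:[2n]\to\F$ is a shared uniformly random function, drawn afresh for each $E$. Each vertex broadcasts the sketch of its own weighted adjacency vector and the sketch of its contribution to its cluster. This takes $O(k\log n)$ bits. By linearity, the sketches of all nodes become public.

The \emph{core} of $E$ is what remains after repeatedly deleting nodes of degree at most $k$. Lemma~\ref{lem:decode} below shows that the sketches reveal the node set of the core and all edges of $E$ outside the core.

\medskip\noindent
\emph{Step 4: Shelves.} Using shared randomness, give each pair $(v,X)$ an independent \emph{level} in $\{0,\dots,L\}$, which is at most $i$ with probability $2^{i-L}$. Let $H_i$ consist of the edges of $H$ of level at most $i$. So $H_L=H$, and $H_{-1}$ has no edges. \emph{Shelf} $i$ is the set
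\[
E_i=\{\text{edges of $H$ of level $i$ that join different components of }H_{i-1}\}.
\]
We process $i=0,\dots,L$ in order. When shelf $i$ starts, the components of $H_{i-1}$ are public, so $E_i$ is publicly specified. We first sketch $E_i$ and decode all edges outside its core.

We then run $\lceil\log z\rceil$ Bor\r{u}vka steps on the core, or none if $z\le k$. The core nodes start as singleton fragments. In each step, the core edges between different fragments form a publicly specified set. Every vertex announces one such edge of its own and one such edge of its cluster, if it knows any. Fragments are merged along the announced edges. Each step is one long round.

\medskip\noindent
\emph{Step 5: Output.} Take a canonical rooted spanning forest of all the edges of $B$ that have become public. If $v$ has parent $X$, then $v$ names a vertex of $N[v]\cap X$. If $X$ has parent $v$, then each $w\in X$ reports whether $w\in N[v]$. This takes one long round. Output a canonical spanning forest of the edges of $G$ revealed here, together with the parent edges of Step 1.

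\subsection{Analysis}

Each lemma below assumes the conclusions of the ones before it. The proofs are in Appendix~\ref{app:ub}. The first three lemmas give the degree reduction.

\begin{lemma}\label{lem:cluster}
With probability $1-O(ne^{-\mu})$, all shifts are at most $R$ and every vertex touches at most $d$ clusters.
\end{lemma}

\begin{lemma}\label{lem:split}
With probability at least $1-e^{-\mu}$, for every set $W$ of clusters there are at most $\kappa|W|$ vertices that are $W$-split.
\end{lemma}

\begin{lemma}\label{lem:degree}
With probability $1-O(nRe^{-\mu})$, we have $W_R=\emptyset$ and $H$ has maximum degree at most $D$. Moreover, $H$ together with the edges announced in Steps 2 and 3 has the same components as $B$.
\end{lemma}

The next two lemmas concern the shelves. The second is the bound on failures that replaces a union bound over nodes.

\begin{lemma}\label{lem:decode}
For a publicly specified $E$, with probability $1-O(n^2e^{-\mu})$ the sketches determine the node set of the core of $E$ and every edge of $E$ outside the core.
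\end{lemma}

\begin{lemma}\label{lem:core}
For each $i$, with probability $1-O(ne^{-\mu})$ every component of the core of $E_i$ has at most $z=32\mu/k$ nodes.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
Since $R$ and $L$ are $O(\log n)$, the conclusions of all the lemmas hold, on all shelves, except with probability $O(n^2e^{-\mu}\log n)\le n^{-c}$. Assume that they do.

\emph{Correctness.} A nonempty component of a core has more than $k$ nodes. So if $z\le k$, all cores are empty. Otherwise, each Bor\r{u}vka step at least halves the number of fragments in each unfinished component of the core, and $\lceil\log z\rceil$ steps connect every component. In both cases, after shelf $i$ the public edges of $E_i$ have the same components as $E_i$. By induction the components of $H_i$ are public and are spanned by public edges.

By Lemma~\ref{lem:degree}, after the last shelf the public edges of $B$ have the same components as $B$. For each edge $(v,X)$ of the forest in Step 5, either $v\in X$ or an edge of $G$ from $v$ to $X$ is revealed. Each cluster is spanned by parent edges. So the output is a spanning forest of $G$.

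\emph{Number of rounds.} Steps 1, 2, 3 and 5 take $O(R)=O(\log n/\log\lambda)$ short rounds and $O(1)$ long rounds. Take $k=\lceil64\ln D\rceil$. Each shelf takes $O(k+\log\log n)=O(\log D)$ long rounds, and there are $O(\log D)$ shelves. For $b\le\log n$ the total is
\[
O\left(\frac{\log n}{\log\lambda}+\frac{\log n}{b}\,(\log\lambda+\log\log n)^2\right).
\]
Choosing $\lambda=2^{\lceil b^{1/3}\rceil}$ gives the first bound.

For $b\ge\log^{3/2}n$, take $\lambda=2^{\lceil\sqrt{\log n}\rceil}$ and $k=\lceil\max\{64\ln D,\sqrt{32\mu}\}\rceil=O(\sqrt{\log n})$. Now $z\le k$, so there are no Bor\r{u}vka steps. Each shelf needs $O(k\log n)=O(b)$ bits per vertex, and the total is $O(R+L)=O(\sqrt{\log n})$ rounds.

\emph{Removing shared randomness.} We follow Newman \cite{newman}. Draw a list of $M$ independent values for all the randomness of the algorithm, where $M$ is the least power of two with $M\ge n^{c+3}$. For a fixed graph, more than $2Mn^{-c}$ of them fail with probability at most $e^{-n^3/3}$. There are fewer than $2^{n^2}$ graphs, so some list has no such graph. Fix that list. In one initial round, the first $\log M=O(\log n)$ vertices each broadcast a private random bit, and these bits select an entry. The failure probability is at most $2n^{-c}$, and $c$ was arbitrary.
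\end{proof}

\appendix

\section{Proofs for the Algorithm}\label{app:ub}

We use the following form of the Chernoff bound. If a sum of independent indicators has mean at most $a$, and $x\ge6a$, then the sum is at least $x$ with probability at most $2^{-x}$.

\subsection{Reducing the Degree}

\begin{proof}[Proof of Lemma~\ref{lem:cluster}]
Some shift exceeds $R$ with probability at most $n\lambda^{-R}\le ne^{-\mu}$.

Fix $v$. For $u$ in the component of $v$, put $Z_u=s_u-\dist(u,v)$, so that $\tau(v)=R-\max_uZ_u$. Suppose that $w\in N[v]$ lies in the cluster with root $u$. A root has $\tau(u)=R-s_u$, and $\tau$ increases by one from parent to child. So
\[
R-Z_u\le R-s_u+\dist(u,w)+1\le\tau(w)+1\le\tau(v)+2 .
\]
It therefore suffices to bound the number of $u$ with $Z_u\ge\max_{u'}Z_{u'}-2$.

If the component has fewer than $\mu$ vertices, there is nothing to prove. Otherwise let $g(\theta)=\sum_u\Pr[Z_u\ge\theta]$, and take the largest integer $\theta$ with $g(\theta)\ge\mu$. The $Z_u$ are independent, so $\max_uZ_u\ge\theta$ except with probability $e^{-\mu}$. For every integer $j$ we have $\Pr[s_u\ge j]=\min\{1,\lambda^{-j}\}$. Hence $g(\theta-2)\le\lambda^3g(\theta+1)<\lambda^3\mu$. By the Chernoff bound, fewer than $6\lambda^3\mu=d$ vertices have $Z_u\ge\theta-2$, except with probability $e^{-\mu}$. A union bound over $v$ completes the proof.
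\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Fix the clusters. Consider a set $W$ of $w\ge1$ clusters and a partition of $W$, such that more than $\kappa w$ vertices touch two members of $W$ in different parts. Each of these vertices independently announces such a pair with probability at least $1/d^2$. The probability that none does is at most $e^{-\kappa w/d^2}=e^{-2\mu w}$.

There are at most $n^{2w}\le e^{\mu w/2}$ choices of $W$ and the partition. Summing over $w$, with probability at least $1-e^{-\mu}$ every such partition separates an announced pair. The partition of $W$ into groups separates no announced pair, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:degree}]
Given $W_j$, at most $\kappa|W_j|$ vertices are $W_j$-split. Each sends $1$ with probability $q$ and touches at most $d$ clusters. So
\[
\E\bigl[\,|W_{j+1}|\bigm|W_j\bigr]\le q\kappa d\,|W_j|=|W_j|/\lambda .
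\]
Thus $\Pr[W_R\neq\emptyset]\le n\lambda^{-R}\le ne^{-\mu}$.

If $X\in W_j$ is touched by more than $D=\mu/q$ vertices that are $W_j$-split, then $X\notin W_{j+1}$ with probability at most $(1-q)^D\le e^{-\mu}$. By a union bound we may assume that this happens for no $X$ and $j$. If $(v,X)\in H$, then $\ell(X)<r(v)$, so $v$ is $W_{\ell(X)}$-split. Hence every cluster has degree at most $D$ in $H$. Every vertex has degree at most $d\le D$.

Finally, let $(v,X)$ be an edge of $B$ that is not in $H$. Then $X\in W_{r(v)}$, so in Step 3 vertex $v$ announced an edge $(v,X')$ with $X'\in W_{r(v)}$. Since $v$ is not $W_{r(v)}$-split, $X$ and $X'$ are in the same group. They are therefore connected by edges announced in Step 2.
\end{proof}

\subsection{Analysis of the Shelves}

\begin{proof}[Proof of Lemma~\ref{lem:decode}]
Call a vector sparse if it has at most $k$ nonzero entries. Any $2k$ columns of the Vandermonde matrix $(y^i)_{0\le i<2k,\ y\in[2n]}$ are independent over $\F$. So at most one sparse vector has a given list of $2k$ power sums. To \emph{test} the sketch of a vector $a$, find this sparse vector if it exists, and accept it if it also matches the last entry of the sketch. If $a$ is sparse, the test returns $a$. If $a$ is not sparse and is independent of $\varphi$, the test accepts with probability at most $1/|\F|\le e^{-\mu}$.

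The decoder repeatedly finds the first remaining node whose sketch passes the test. It records the edges and weights that the test returns, subtracts them from the sketches of their other endpoints, and deletes the node. Weights lie in $[n]$, so they are nonzero in $\F$. If no test errs, the decoder deletes exactly the nodes outside the core and learns all their edges. This error-free execution makes $O(n^2)$ tests, on vectors that do not depend on $\varphi$. A union bound over those tests proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Fix $H$, which is independent of the levels. We first show that for any fixed set $U$ of $u$ nodes,
\begin{equation}\label{eq:dense}
\Pr\bigl[U\text{ spans at least }ku/2\text{ edges of }E_i\bigr]\le e^{-ku/16}.
\end{equation}

For $i=0$, the set $U$ spans at most $Du/2$ edges of $H$, and each has level $0$ with probability at most $1/D$. The Chernoff bound gives probability at most $2^{-ku/2}$.

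For $i\ge1$, condition on $H_i$. Each of its edges then belongs to $H_{i-1}$ according to an independent fair coin. Scan the edges of $H_i$ inside $U$ in a fixed order, maintaining a forest that is initially empty. If the endpoints of the current edge are already connected in the forest, skip it. Otherwise reveal its coin, and add it to the forest if it belongs to $H_{i-1}$.

The forest is contained in $H_{i-1}$, so no edge of $E_i$ is skipped. At most $u-1$ edges are added. So the event in \eqref{eq:dense} implies that at least $K=\lceil ku/2\rceil$ coins are revealed, and that fewer than $u\le K/4$ of the first $K$ coins add an edge. By Hoeffding's inequality this has probability at most $e^{-K/8}$, which proves \eqref{eq:dense}.

A component of the core with $u$ nodes is connected in $H$ and spans more than $ku/2$ edges of $E_i$. A connected set of $u$ nodes is the set visited by some walk of length $2(u-1)$. So $H$ has at most $2nD^{2u}\le2ne^{ku/32}$ such sets, where we used $k\ge64\ln D$. The probability that some component has more than $z$ nodes is therefore at most
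\[
\sum_{u>z}2n\,e^{-ku/32}\le4n\,e^{-kz/32}=4ne^{-\mu}.\qedhere
\]
\end{proof}

\section{Proof of the Switching Lemma}\label{app:lb}

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
Suppose that more than $m^{0.99m}$ permutations $\pi\subseteq\Gamma$ have $\sw(\pi)<m^{3/2}$, and let $\pi$ be uniformly distributed among them. We show that a random pair is switchable with too large a probability.

\emph{Making two coordinates nearly independent.} Let $i_1,\dots,i_m$ be an independent uniformly random ordering of $[m]$. For $0\le s<m$, let $h_s$ be the entropy of $\pi(i_{s+1})$ given the ordering and $\pi(i_1),\dots,\pi(i_s)$. By the symmetry between $i_{s+1}$ and $i_{s+2}$, the difference $h_s-h_{s+1}$ is the mutual information between $\pi(i_{s+1})$ and $\pi(i_{s+2})$ under the same conditioning. In particular $h_s$ is nonincreasing.

We have $h_0\le\ln m$ and $\sum_sh_s>0.99\,m\ln m$. Hence $h_s\ge0.98\ln m$ for all $s\le\lfloor m/2\rfloor$. So we can fix an $s<\lfloor m/2\rfloor$ with $h_s-h_{s+1}\le(\ln m)/m$.

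Let $Z$ consist of $i_1,\dots,i_s$ and their images under $\pi$, and let $(i,j)=(i_{s+1},i_{s+2})$. Given $Z$, the pair $(i,j)$ is a uniform pair of distinct remaining indices, independent of $\pi$. Let $p_i$ be the distribution of $\pi(i)$ given $Z$. By the inequalities of Pinsker and Jensen, the total variation distance between the conditional distribution of $(\pi(i),\pi(j))$ and $p_i\times p_j$ is at most $\sqrt{(\ln m)/m}$, on average over $Z,i,j$.

Put $o_{ij}=\sum_x\min\{p_i(x),p_j(x)\}$. Suppose $(x,y)$ is drawn from $p_i\times p_j$. With probability at least $o_{ij}^2$, both $p_j(x)$ and $p_i(y)$ are positive, and then $(j,x),(i,y)\in\Gamma$. Therefore
\begin{equation}\label{eq:sw}
\Pr\bigl[\{i,j\}\text{ is switchable for }\pi\bigr]\ge(\E\,o_{ij})^2-\sqrt{(\ln m)/m}.
\end{equation}

\emph{Bounding the overlap.} Let $\tilde p_i(x)=p_i(x)$ if $p_i(x)\le m^{-0.9}$, and $\tilde p_i(x)=0$ otherwise. Let $a_i=\sum_x\tilde p_i(x)$. Fewer than $m^{0.9}$ values have probability above $m^{-0.9}$. So the entropy of $p_i$ is at most $\ln2+(0.9+0.1a_i)\ln m$. Its average is $h_s\ge0.98\ln m$, and so $\E\,a_i\ge3/4$.

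Next, $\min\{p_i(x),p_j(x)\}\ge m^{0.9}\,\tilde p_i(x)\tilde p_j(x)$. Fix $Z$, and for the moment draw $i$ and $j$ independently from the remaining indices. By Cauchy--Schwarz,
\[
\E_{i,j}\,o_{ij}\ge m^{0.9}\sum_x\bigl(\E_i\,\tilde p_i(x)\bigr)^2\ge m^{-0.1}(\E_i\,a_i)^2 .
\]
The terms with $i=j$ contribute at most $2/m$. Removing them and averaging over $Z$ gives
\[
\E\,o_{ij}\ge\tfrac9{16}m^{-0.1}-\tfrac2m\ge\tfrac12m^{-0.1}.
\]

By \eqref{eq:sw}, the pair $\{i,j\}$ is switchable with probability at least $m^{-0.2}/5$. But this pair is uniform and independent of $\pi$, so the same probability equals $\E\,\sw(\pi)/\binom m2\le3m^{-1/2}$. For large $m$ this is a contradiction.
\end{proof}

\end{document}
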